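# The refined Klemm–Mariño formula in integral curve classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the K-theoretic stable pair invariants of the local Enriques surface in every integral curve class. The result is an explicit product formula that refines the Klemm–Mariño formula, proved by Oberdieck, in two independent ways. Modulo torsion, it proves Oberdieck's conjectures on refined stable pair and Vafa–Witten invariants. In the unrefined limit, it determines the Gromov–Witten invariants in all genera including their dependence on torsion.

## 1. Introduction

### 1.1 Notation

Let $Y$ be an Enriques surface with canonical class $K$. Put
$$\widetilde\Lambda=H_2(Y,\mathbb Z)=\operatorname{Pic}Y,\qquad \Lambda=\widetilde\Lambda/\langle K\rangle\cong U\oplus E_8(-1).$$
Write $\bar\gamma\in\Lambda$ for the image of $\gamma\in\widetilde\Lambda$. Let $\Lambda_+$ be the set of $\beta\in\Lambda$ with $\beta^2\ge0$ and positive degree. For $\bar\gamma\neq0$ let
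$$N_{g,\gamma}=\int_{[\overline M_g(Y,\gamma)]^{\rm vir}}(-1)^{g-1}\lambda_{g-1},\qquad N_{g,\bar\gamma}=N_{g,\gamma}+N_{g,\gamma+K}.$$

The torus $\mathbb T=\mathbb C^*$ scales the fibres of the threefold $K_Y$ with character $t$. The Nekrasov–Okounkov refined stable pair invariants and their generating series are
$$\mathsf{PT}_{n,\gamma}(t)=\chi\big(P_{n,\gamma}(K_Y),\widehat{\mathcal O}^{\rm vir}\big),\qquad Z(p,t,Q)=\sum_{n,\gamma}\mathsf{PT}_{n,\gamma}(t)(-p)^nQ^\gamma .$$
Let $\bar Z$ be the specialization $Q^K=1$, which forgets torsion.

Define $\Omega_d(p,t)=\sum_{a\in\mathbb Z,\,b\in\frac12\mathbb Z}\omega(d,a,b)p^at^b$ by
$$\sum_d\Omega_d\,q^d=\prod_{m\ge1}\frac1{(1-q^m)^8}\prod_{m\text{ odd}}\frac{1}{(1-q^m)^2(1-tq^m)(1-t^{-1}q^m)\prod_{\pm,\pm}(1-p^{\pm1}t^{\pm1/2}q^m)}.$$
Define $\omega_g(d)$ by $\Omega_d(e^z,1)=\sum_g(-1)^{g-1}\omega_g(d)z^{2g-2}$. Odd indices are always positive, and $[k]_t=(t^{k/2}-t^{-k/2})/(t^{1/2}-t^{-1/2})$.

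### 1.2 Previously known results

**The Klemm–Mariño formula.** The main theorem of Oberdieck [O1], conjectured in [KM], is
$$N_{g,\beta}=2\sum_{k\mid\beta,\ k\text{ odd}}k^{2g-3}\,\omega_g\Big(\frac{\beta^2}{2k^2}\Big)\qquad(\beta\in\Lambda_+).\tag{1.1}$$
Equivalently, it computes $\bar Z$ at $t=1$.

**Torsion.** By [O1, Appendix C], $N_{g,\gamma}=N_{g,\gamma+K}$ when $2\nmid\bar\gamma$. That appendix also treats $\gamma^2=0$ and leaves the remaining classes open. Guo, Wu and You [GWY] recently proved the Virasoro constraints for $Y$ in integral classes. These constraints are the input to the genus one recursion of Maulik and Pandharipande [MP].

**Refinement.** In [O2], Oberdieck conjectured that $\log\bar Z$ equals
$$\mathcal L^0:=2\sum_{\beta\in\Lambda_+}\sum_{k\text{ odd}}\frac1k\,\Omega_{\beta^2/2}(p^k,t^k)\,Q^{k\beta}.\tag{1.2}$$
He showed that this is equivalent to a formula for the refined Vafa–Witten invariants $\mathsf{VW}(v)$ of [Th1, Liu], and checked special cases. The analogue for K3 surfaces is a theorem of Thomas [Th2]. To my knowledge the Enriques conjecture has remained open.

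### 1.3 New results

**Theorem A.** *For every Enriques surface,*
$$Z=\prod_{\beta\in\Lambda_+}\prod_{a,b}\left(\frac{1-p^{2a}t^{2b}Q^{2\gamma+K}}{(1-p^at^bQ^{\gamma})(1-p^at^bQ^{\gamma+K})}\right)^{\omega(\beta^2/2,\,a,\,b)},$$
*where $\gamma$ is either lift of $\beta$. In particular $\log\bar Z=\mathcal L^0$.*

For a Chern character $v=(r,\beta,n)\in\mathbb Z\oplus\Lambda\oplus\mathbb Z$ put $v^2=\beta^2-2rn-r^2$. Define $b(j;t)$ for $j\in\frac12\mathbb Z$ by
$$\sum_jb(j;t)q^j=q^{-1/2}\prod_{m\ge1}\frac1{(1-tq^m)(1-q^m)^{10}(1-t^{-1}q^m)}.$$
Thus $b(k-\frac12;t)$ is the normalized $\chi_{-t}$-genus of $\operatorname{Hilb}^kY$, and $b(j;t)=0$ for $j\in\mathbb Z$.

**Corollary B** (the main conjecture of [O2]). *For every effective $v$, the invariant $\mathsf{VW}(v)$ equals*
$$\mathsf{VW}^0(v):=2\sum_{k\mid v,\ k\text{ odd}}\frac1{k[k]_t}\,b\Big(\frac{v^2}{2k^2};t^k\Big).$$

**Corollary C** (the Klemm–Mariño formula with torsion). *For all $g$ and all $\alpha\in\widetilde\Lambda$ with $\bar\alpha\in\Lambda_+$,*
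$$N_{g,2\alpha}-N_{g,2\alpha+K}=2^{2g-2}N_{g,\bar\alpha}.$$
*Explicitly, with the sign $+$ for $\gamma=2\alpha$ and $-$ for $\gamma=2\alpha+K$,*
$$N_{g,\gamma}=\sum_{k\mid\bar\alpha,\ k\text{ odd}}k^{2g-3}\left(\omega_g\Big(\frac{2\alpha^2}{k^2}\Big)\pm2^{2g-2}\,\omega_g\Big(\frac{\alpha^2}{2k^2}\Big)\right).$$

For example, if $\alpha^2=2$ then $N_{1,2\alpha}=5280$ and $N_{1,2\alpha+K}=5248$.

### 1.4 Method and inputs

There are three new steps.

1. The part of $Z$ that detects torsion is $Z$ itself with all variables squared (§2).
2. The refined series is quasimodular to every order at $t=1$. To prove this we express it through equivariant descendents and transfer these to the Gromov–Witten theory of $Y$ (§§3–4).
3. An argument with elliptic functions settles classes of divisibility two (§5).

The induction on divisibility in §5 follows the strategy of [O1].

The main external inputs are stated where they are used. They are the toric descendent correspondences of Pandharipande and Pixton, the quasi-Jacobi theorem of [O1], and the structure theorems of [O2]. The last of these rest on the wall-crossing of Kuhn, Liu and Thimm [KLT]. Theorem 2.2 and Corollary C do not depend on [O2].

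All invariants are deformation invariant, so we take $Y$ generic, and in particular unnodal. Then every effective divisor is nef. By Riemann–Roch, a nonzero $\delta\in\widetilde\Lambda$ is therefore effective if and only if $\bar\delta\in\Lambda_+$.

## 2. Fixed loci and torsion

Let $X$ be the total space of $L$, where $L=K_Y$ or $L=\mathcal O_Y$. Put $t=e^\varepsilon$. Let $T$ be the virtual tangent class of $P_{n,\gamma}(X)$ restricted to the fixed locus, and let $N$ be its moving part. For $L=K_Y$, localization and virtual Riemann–Roch (see [Th1, §2]) give
$$\mathsf{PT}_{n,\gamma}=\int_{[P_{n,\gamma}(X)^{\mathbb T}]^{\rm vir}}\frac{\widehat A(T)}{e(N)}.\tag{2.1}$$
Here $\widehat A$ is the multiplicative class of $x/(e^{x/2}-e^{-x/2})$. The integral also makes sense for $L=\mathcal O_Y$.

Write $\chi(A,B)$ for the class of $R\mathcal Hom(A,B)$ pushed forward along $Y$. Write $\equiv$ for equality of equivariant Chern characters in rational cohomology. Since $K$ is torsion, Grothendieck–Riemann–Roch gives
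$$\chi(A,B\otimes K_Y)\equiv\chi(A,B),\qquad\chi(A,B)^\vee\equiv\chi(B,A).\tag{2.2}$$

### 2.1 The fixed loci

The sheaf of a fixed pair has weight decomposition $\bigoplus_{i\ge0}F_i\otimes L^{-i}t^{-i}$. A fixed pair is thus a chain
$$\mathcal O_Y\to F_0\to F_1\to\cdots$$
in which each $\mathcal O_Y\to F_i$ is a stable pair on $Y$. Choose $m$ larger than the degree of $\gamma$ with respect to an ample divisor. Then $F_i=0$ for $i\ge m$.

Put $F=\sum F_it^{-i}$. The Koszul resolution of the zero section and (2.2) give
$$T\equiv\chi(\mathcal O,F)-t\,\chi(F,\mathcal O)-(1-t)\chi(F,F)\equiv V-tV^\vee,\tag{2.3}$$
where $V=\chi(\mathcal O,F)-\chi(F,F)$ has rank $n+\gamma^2$.

The derived dual of $[\mathcal O_Y\to F_i]$ is a sheaf $J_i=I_{Z_i}(\gamma_i)$, with $Z_i$ of finite length $n_i$. Dualizing identifies the fixed locus with the nested Hilbert scheme of chains of nonzero maps
$$\mathcal O_Y=J_m\to J_{m-1}\to\cdots\to J_0;$$
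see [PT1, Appendix B] and [GT]. With $\delta_i=\gamma_i-\gamma_{i+1}$ we have
$$\gamma=\sum_i(i+1)\delta_i,\qquad n=\sum_i\big(n_i-\gamma_i^2/2\big).\tag{2.4}$$
Let $M=M(\boldsymbol\delta,\mathbf n)$ be the open and closed subscheme on which the $\delta_i$ and $n_i$ are fixed. It is empty unless every $\delta_i$ is effective or zero, which we assume from now on.

Put $\mathcal H=\prod_{i<m}\operatorname{Hilb}^{n_i}Y$, with universal ideals $\mathcal I_i$ and $\mathcal I_m=\mathcal O$. Let
$$E_i=R\mathcal Hom_\pi\big(\mathcal I_{i+1},\mathcal I_i(\delta_i)\big),\qquad\pi:\mathcal H\times Y\to\mathcal H.$$
The fibrewise $\operatorname{Ext}^2$ is dual to a subspace of $H^0(K-\delta_i)$, which vanishes because $p_g(Y)=0$. So $E_i$ is a complex of vector bundles $[E_i^0\to E_i^1]$.

It follows that $M$ is the zero scheme of the tautological section of $\bigoplus E_i^1(h_i)$ on the fibre product of the $\mathbb P(E_i^0)$ over $\mathcal H$. Here $h_i$ is the $i$-th hyperplane class. The universal $J_i$ is $\mathcal I_i(\gamma_i+h_i+\dots+h_{m-1})$.

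The following is a case of the Gholampour–Thomas formula [GT]. We include the proof.

**Lemma 2.1.** *The pushforward of $\prod h_i^{a_i}\cap[M]^{\rm vir}$ to $H_*(\mathcal H,\mathbb Q)$ is*
$$\prod_ic_{a_i+1-\operatorname{rk}E_i}(-E_i)\cap[\mathcal H].\tag{2.5}$$
*The contribution of $M$ to (2.1) is the same for $K_Y$ and $Y\times\mathbb C$. It depends only on the $\bar\delta_i$ and the $n_i$.*

*Proof.* The fixed part of (2.3) is
$$\chi(\mathcal O,F_0)+\sum_{i<m}\big(\chi(F_i,F_{i+1})-\chi(F_i,F_i)\big)=\sum_{i<m}\big(\chi(J_{i+1},J_i)-\chi(J_i,J_i)\big).$$
This equals $T_{\mathcal H}+\sum_i(E_i(h_i)-\mathcal O)$, the virtual tangent class of the zero scheme above.

By Siebert's formula [Si], the virtual class of a projective scheme depends only on the scheme and the Chern classes of its virtual tangent class. Hence $[M]^{\rm vir}$ is the localized Euler class of $\bigoplus E^1_i(h_i)$. The projective bundle formula gives (2.5).

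By (2.3), the integrand of (2.1) is a series in the $h_i$ with coefficients in $H^*(\mathcal H,\mathbb Q)((\varepsilon))$. By Grothendieck–Riemann–Roch, these coefficients and the classes (2.5) depend only on the $\bar\delta_i$ and the $n_i$. ∎

### 2.2 The doubling identity

**Theorem 2.2.** *We have*
$$(1-Q^K)\,Z(p,t,Q)=(1-Q^K)\,Z(p^2,t^2,Q^2),$$
*where $Q^2$ denotes the substitution $Q^\gamma\mapsto Q^{2\gamma}$.*

*Proof.* Fix $\bar\gamma$ and take $m$ even. We determine which $M(\boldsymbol\delta,\mathbf n)$ contribute to the left side.

*Step 1: we may assume $\delta_i=0$ for all even $i$.* Otherwise take the smallest even $i$ with $\delta_i\ne0$, and replace $\delta_i$ by $\delta_i+K$. The new class is again effective and nonzero, so this operation is an involution. It preserves $n$, and it preserves the contribution by Lemma 2.1. Since $i+1$ is odd, (2.4) shows that it changes $\gamma$ to $\gamma+K$. The two terms cancel because $(1-Q^K)(1+Q^K)=0$.

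*Step 2: we may assume $n_i=n_{i+1}$ for all even $i$.* Now $E_i=\chi(\mathcal I_{i+1},\mathcal I_i)$ has rank $1-n_i-n_{i+1}$. By (2.5), it suffices to show that $c_k(-E_i)=0$ when $n_i\neq n_{i+1}$ and $k\ge n_i+n_{i+1}$.

The zero scheme construction, applied to this single map, shows that these classes are pushed forward from the scheme of nonzero maps $I_{Z_{i+1}}\to I_{Z_i}$. That scheme is empty if $n_{i+1}<n_i$. If $n_{i+1}>n_i$, the same argument applies to $\chi(\mathcal I_i,\mathcal I_{i+1})\equiv E_i^\vee$. (This vanishing is also a special case of [CO].)

*Step 3: the remaining components.* On these, each map $J_{2j+1}\to J_{2j}$ is an isomorphism. So $M$ is isomorphic to the component $M'$ parametrizing the chains $(J_0,J_2,J_4,\dots)$. Its invariants satisfy $(n,\gamma)=(2n',2\gamma')$, and every component $M'$ arises exactly once.

We have $F(t)=(1+t^{-1})F'(t^2)$. Substituting in (2.3) gives
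$$T(t)\equiv(1+t^{-1})T'(t^2)\equiv T'(t^2)+U-U^\vee,\qquad U=t^{-1}V'(t^2).$$
All weights of $U$ are odd. Hence the fixed parts of $T$ and $T'$ agree, and so do the virtual classes of $M$ and $M'$.

A moving Chern root $x$ contributes the odd function $1/(e^{x/2}-e^{-x/2})$ to (2.1). So $U-U^\vee$ contributes $(-1)^{\operatorname{rk}V'}=(-1)^{n'}$. If $M'$ contributes $c(t)(-p)^{n'}Q^{\gamma'}$ to $Z$, then $M$ contributes $c(t^2)(-p^2)^{n'}Q^{2\gamma'}$. ∎

Step 3 parallels the treatment of uniformly thickened pairs on $K3\times\mathbb C$ in [PT2, Th2].

## 3. The descendent correspondence for $Y\times\mathbb P^1$

Let $W$ be a smooth projective threefold, possibly with a torus action, and let $\mathbb F$ be the universal sheaf of stable pairs. For a polynomial $A$ in the descendents $\tau_j(a)=\pi_*(\operatorname{ch}_{j+2}(\mathbb F)\,a)$, put
$$Z_{\rm P}(W|A)_\gamma=\sum_n(-p)^n\int_{[P_{n,\gamma}(W)]^{\rm vir}}A.$$
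Let $Z'_{\rm GW}$ be the disconnected Gromov–Witten series without contracted connected components, with genus weight $u^{2g-2}$.

Pandharipande and Pixton associate to $A$ a Gromov–Witten insertion $\overline A$. It is a *finite* $\mathbb C((u))$-linear combination of descendent monomials, independent of $\gamma$. The *correspondence* is the statement that $Z_{\rm P}(W|A)_\gamma$ is rational in $p$ and that
$$p^{-d/2}Z_{\rm P}(W|A)_\gamma=(-iu)^{d}\,Z'_{\rm GW}(W|\overline A)_\gamma,\qquad p=e^{iu},\quad d=c_1(W)\cdot\gamma.$$
There is also a version relative to a smooth divisor [PP2, Conjecture 4]. We use three of their results.

* **(P1)** The correspondence holds equivariantly for toric threefolds [PP1].
* **(P2)** The relative correspondence holds equivariantly for $\mathbb P(L_0\oplus L_\infty)/D_\infty$, where $L_0,L_\infty$ are line bundles on a projective toric surface $D$ [PP2, Theorem 2].
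* **(P3)** The absolute and relative correspondences are compatible with the degeneration formulas [PP2, §1].

From now on $\mathbb T$ acts on products with $\mathbb P^1$ through the factor $\mathbb P^1$, with tangent character $t$ at $0$.

**Lemma 3.1.** *Let $S$ be a smooth projective rational surface and $C\subset S$ a smooth rational curve. The $\mathbb T$-equivariant correspondence holds for $W=S\times\mathbb P^1$ relative to $D=C\times\mathbb P^1$.*

*Proof.* We use the standard inversion of the degeneration formula. The surface $S$ deforms to a toric surface, so the absolute correspondence for $W$ holds by (P1).

Degenerate $W$ to the normal cone of $D$. The special fibre is $W\cup_DP$ with $P=\mathbb P(N_{D/W}\oplus\mathcal O)$. Since $D$ is toric, (P2) applies to $P/D_\infty$.

Fix $\gamma$ with $e=\gamma\cdot D\ge0$, and a monomial $A$. We use induction on the degree of $\gamma$, and then on the number of factors of $A$. Let $B$ be a monomial in descendents of classes pushed forward from $D$. Specialize these classes to the section $D_0\subset P$ disjoint from $D_\infty$. The degeneration formula reads
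$$Z_{\rm P}(W|AB)_\gamma=\sum_{|\mu|=e}\mathsf M_{B,\mu}\,Z_{\rm P}(W/D\,|A|\,\mu)_\gamma+\cdots.$$
Here $\mu$ runs over the Nakajima basis of $\operatorname{Hilb}^eD$. In each omitted term, the factor from $W/D$ has smaller degree or fewer insertions.

Up to nonzero normalizing factors, $\mathsf M_{B,\mu}$ is the series of $P/D_\infty$ in $e$ times the fibre class, with insertion $B$ and boundary condition dual to $\mu$. The moduli space of lowest Euler characteristic in this class is $\operatorname{Hilb}^eD$. On it, $B$ is an arbitrary monomial in the Künneth components of $\operatorname{ch}(\mathcal O_{\mathcal Z})$, where $\mathcal Z$ is the universal subscheme. These monomials span $H^*(\operatorname{Hilb}^eD,\mathbb Q)$ [LQW]. Taking the lowest coefficient in $p$ and setting $\varepsilon=0$, we see that $\mathsf M$ has full column rank over $\mathbb Q(p,\varepsilon)$.

So the displayed equations determine the relative series and show that they are rational. By (P3) and induction, the normalized Gromov–Witten series satisfy the same equations. Hence the two agree. ∎

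**Proposition 3.2.** *The $\mathbb T$-equivariant correspondence holds for $Y\times\mathbb P^1$ in every integral curve class.*

*Proof.* We use the simplest "flower pot" degeneration of an Enriques surface (cf. [Mo]).

Let $\iota(x,y)=(-x,-y)$ act on $\mathbb P^1\times\mathbb P^1$, and let $o=(0,0)$. Consider the $(4,4)$-forms spanned by the $x^iy^j$ with $i+j$ even. Let $f_1$ be a general such form, and let $f_0$ be general among those vanishing at $o$. The curve $f_0=0$ has a node at $o$, is smooth elsewhere, and misses the other fixed points of $\iota$.

Over a small disc, the family of double covers $\xi^2=f_0+\lambda f_1$ has smooth total space. The involution $(x,y,\xi)\mapsto(-x,-y,-\xi)$ has a single fixed point. Blow up this point and take the quotient. We obtain a projective family with smooth total space whose general fibre is an Enriques surface.

The function $\lambda$ has a nondegenerate critical point at the fixed point. So the central fibre is a reduced normal crossing union
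$$Y_0=S\cup_C\mathbb P^2,$$
with $C\subset\mathbb P^2$ a smooth conic. Here $S$ is the quotient of a K3 surface by an involution whose fixed locus is $C$. Thus $h^1(\mathcal O_S)=0$ and $-2K_S\sim C$, so $S$ is rational by Castelnuovo's criterion.

We claim that $H_2(Y,\mathbb Z)\to H_2(Y_0,\mathbb Z)$ is injective. (This condition is also used in [GWY] to retain torsion.) The collapsing map $Y\to Y_0$ contracts the fibres of a circle bundle $\Sigma\to C$ of Euler number $\pm4$, and is a homeomorphism elsewhere. As $\Sigma$ is a lens space, $H_2(\Sigma,\mathbb Z)=0$. So $H_2(Y)$ injects into $H_2(Y,\Sigma)\cong H_2(Y_0,C)$. This injection factors through $H_2(Y_0)$, which proves the claim.

By duality, all rational cohomology classes of $Y$ extend over the family. By the claim, the degeneration formula separates integral curve classes. Now multiply the family by $\mathbb P^1$, apply Lemma 3.1 to both components, and use (P3). ∎

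Let $W=Y\times\mathbb P^1$, and let $Z_{\rm P}(A)$ be the sum of the series $Z_{\rm P}(W|A)_{(\gamma,0)}Q^\gamma$. Put $Z_1=Z|_{t=1}$.

A fixed pair of class $(\gamma,0)$ is a disjoint union of pairs over $0$ and over $\infty$. By localization and Lemma 2.1, $Z_{\rm P}(1)=Z_1^2$. Likewise, each of $0$ and $\infty$ contributes $N_{g,\gamma}$ to the connected Gromov–Witten invariant. With $p=e^z$ and $z=iu$, we obtain
$$\log Z_1=\sum_{g,\gamma}(-1)^{g-1}N_{g,\gamma}\,z^{2g-2}Q^\gamma.\tag{3.1}$$

**Proof of Corollary C.** The quotient of the group ring by $1+Q^K$ records the differences between the coefficients of $Q^\gamma$ and $Q^{\gamma+K}$. In this quotient, Theorem 2.2 gives $\log Z_1(p,Q)=\log Z_1(p^2,Q^2)$. By (3.1), the coefficient of $z^{2g-2}Q^{2\alpha}$ is the first formula. Combining it with (1.1) gives the second. ∎

## 4. Quasimodularity of the refined series

We now work modulo torsion. Choose isotropic $s,f\in\Lambda_+$ with $s\cdot f=1$, so that $\Lambda=\langle s,f\rangle\oplus E_8(-1)$. For a series $G=\sum_{\beta\in\Lambda_+\cup\{0\}}G_\beta Q^\beta$ and $\ell\ge0$, put
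$$G^{(\ell)}(q,x)=\sum_{\beta\cdot f=\ell}G_\beta\,q^{\beta\cdot s}e^{\beta\cdot x},\qquad x\in E_8(-1)\otimes\mathbb C.$$
Each power of $q$ receives finitely many terms.

Let $q=e^{2\pi i\tau}$. Let $\mathcal M=\operatorname{QMod}(\Gamma_0(2))[\Delta^{-1}]$ be the ring of quasimodular forms for $\Gamma_0(2)$ with poles allowed at the cusps. Its elements may have mixed weight.

Let $\mathcal R$ be the set of series $G$ with complex coefficients such that every $x$-Taylor coefficient of every $G^{(\ell)}$ lies in $\mathcal M$. This is a $\mathbb C$-algebra.

By [O1, Theorem 4.3], the descendent series of $Y$ with tautological insertions are quasi-Jacobi forms for $\Gamma_0(2)$, with poles at the cusps. Taking Taylor coefficients [O1, Lemma 2.12] gives:

* **(M)** For $g,n\ge1$ and $a_i\in H^*(Y)$,
$$\sum_{\beta\in\Lambda_+}Q^\beta\int_{[\overline M_{g,n}(Y,\beta)]^{\rm vir}}\lambda_j\prod_i\psi_i^{k_i}\operatorname{ev}_i^*a_i\ \in\ \mathcal R.$$
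For $\ell\ge1$, the Taylor coefficients of $(\sum_\beta N_{g,\beta}Q^\beta)^{(\ell)}$ also lie in $\mathcal M$.

The genus zero invariants of $Y$ in nonzero classes vanish for dimension reasons.

**Proposition 4.1.** *Each coefficient of $Q^\beta\varepsilon^k$ in $\mathcal L:=\log\bar Z$ is rational in $p$. After substituting $p=e^z$, every coefficient of $\mathcal L^{(\ell)}$ in the variables $\varepsilon,z,x$ lies in $\mathcal M$, for all $\ell\ge1$.*

*Proof.* By Lemma 2.1 we may compute (2.1) on $Y\times\mathbb C\subset W$. Let $\iota_0:Y\times\{0\}\to W$ be the inclusion, and put $\mathsf F=L\iota_0^*\mathbb F$. On the fixed locus, $\mathsf F=(1-t^{-1})F$, where $F$ describes the part of the pair over $0$. For this part, (2.3) gives
$$(1-t^{-1})\,T\equiv\chi(\mathcal O,\mathsf F)+\chi(\mathsf F,\mathcal O)-\chi(\mathsf F,\mathsf F).$$

The Künneth components of $\operatorname{ch}(\mathsf F)$ are the descendents $\tau_j(\iota_{0*}a)$ with $a\in H^*(Y)$. Apply Grothendieck–Riemann–Roch and divide by $1-e^{-\varepsilon}$. This expresses each $\operatorname{ch}_k(T)$ as a polynomial in these descendents with coefficients in $\mathbb Q[\varepsilon^{\pm1}]$. The polynomial does not depend on $n$ or $\beta$. Hence the degree $k$ part of $\widehat A(T)$ is also such a polynomial, which we call $A_k$.

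The virtual dimension is zero, so $A_k$ contributes exactly the $\varepsilon^k$ term of (2.1). In $Z_{\rm P}(A_k)$, the part over $\infty$ contributes a factor $\bar Z_1$. By Proposition 3.2,
$$\frac{\bar Z}{\bar Z_1}=\sum_{k\ge0}\frac{Z_{\rm P}(A_k)}{Z_{\rm P}(1)}=1+\sum_{k\ge1}\varepsilon^k\left.\frac{Z'_{\rm GW}(\overline{A_k})}{Z'_{\rm GW}(1)}\right|_{\varepsilon=1}.$$
Proposition 3.2 also gives the asserted rationality.

Each quotient on the right is a polynomial, with coefficients in $\mathbb C((z))$, in finitely many connected descendent series of $W$ having at least one marking. By localization, the genus $g$ term of such a series is a sum of descendent integrals on $Y$ against
$$\sum_j(-1)^j\lambda_j(\pm\varepsilon)^{g-1-j}.$$
By (M), these connected series lie in $\mathcal R[[z]]$ when $\varepsilon=1$.

Therefore $\bar Z/\bar Z_1\in1+\varepsilon\,\mathcal R((z))[[\varepsilon]]$, and its logarithm lies in $\mathcal R((z))[[\varepsilon]]$. The remaining term $\log\bar Z_1$ is covered by (3.1) and (M). ∎

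We use the Eisenstein series $G_k(q)=-\frac{B_k}{2k}+\sum_{n\ge1}\sigma_{k-1}(n)q^n$ and the theta functions
$$\Theta(p,q)=(p^{1/2}-p^{-1/2})\prod_{m\ge1}\frac{(1-pq^m)(1-p^{-1}q^m)}{(1-q^m)^2},\qquad\vartheta(q,x)=\sum_{\alpha\in E_8(-1)}q^{-\alpha^2/2}e^{\alpha\cdot x}.$$
Recall that
$$\Theta(e^z,q)=z\exp\Big(-2\sum_{k\ge2\text{ even}}G_k(q)\frac{z^k}{k!}\Big).\tag{4.1}$$

**Lemma 4.2.** *The conclusions of Proposition 4.1 also hold for $\mathcal L^0$.*

*Proof.* Rationality is clear. The product defining $\Omega_d$ gives
$$(\mathcal L^0)^{(1)}=2\,\vartheta(q,x)\,\frac{\eta(2\tau)^8}{\eta(\tau)^{16}}\prod_{y\in\{t,\ pt^{1/2},\ pt^{-1/2}\}}\frac{\Theta(y,q^2)}{\Theta(y,q)}.$$
Let $\phi_j$ be its part of total degree $j$ in $(\varepsilon,z,x)$. The eta quotient has weight $-4$, and the degree $i$ Taylor coefficients of $\vartheta$ have weight $4+i$. By (4.1), the coefficients of $\phi_j$ are elements of $\mathcal M$ of weight $j$.

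Comparing Fourier coefficients in (1.2) shows that the degree $j$ part of $(\mathcal L^0)^{(\ell)}$ is
$$\frac1\ell\sum_{\substack{ad=\ell\\a\text{ odd}}}\ \sum_{b\bmod d}a^j\,\phi_j\Big(\frac{a\tau+b}d\Big).$$
This is the weight $j$ Hecke operator for $\Gamma_0(2)$, which preserves $\mathcal M$. ∎

Put $w=q^2$ and $\Bbbk=\mathbb C\big(G_2(w),G_4(w),G_6(w)\big)$. The three generators are algebraically independent. The next lemma is a mixed weight form of the arguments in [O1, §§2.6, 6.3].

**Lemma 4.3.** *Let $h\in\mathcal M$ be a Laurent series in $q^\ell$. If $\ell\ge3$, then $h$ is constant. If $\ell=2$, then $h\in\Bbbk$.*

*Proof.* Let $h_k$ be the weight $k$ part of $h$. Then $h_k(\tau+1/\ell)$ is quasimodular of weight $k$ for some congruence subgroup. Quasimodular forms of different weights are linearly independent, so each $h_k$ is invariant under $\tau\mapsto\tau+1/\ell$.

The almost holomorphic completion $\widehat h_k$ is unique, so it is invariant too. Thus $\widehat h_k$ transforms with weight $k$ under
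$$\begin{pmatrix}1&1/\ell\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad-1.$$

For $\ell\ge3$ these generate a dense subgroup of $\mathrm{SL}_2(\mathbb R)$ [O1, Lemma 2.8]. Then $\widehat h_k$ is invariant under all of $\mathrm{SL}_2(\mathbb R)$. So it is zero if $k\ne0$ and constant if $k=0$.

For $\ell=2$, the function $\widehat h_k(\tau/2)$ transforms under $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, which generate $\mathrm{SL}_2(\mathbb Z)$. So $h_k$ is a level one quasimodular form in $w$, with at most a pole at the cusp. ∎

## 5. Proof of Theorem A

### 5.1 Input from wall-crossing

For a function $\varphi$ on Chern characters and $\beta\in\Lambda_+$, put
$$\mathcal T_\beta(\varphi)=\sum_{r,n\ge0}(-1)^{r-1}[n+r]_t\,\varphi(r,\beta,n)\,p^n+\sum_{r,n>0}(-1)^{r-1}[n+r]_t\,\varphi(r,\beta,n)\,p^{-n}.$$
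The *divisibility* of $v=(r,\beta,n)$ is $\operatorname{div}v=\gcd(r,\beta,n)$. Its *type* is even if $r/\gcd(r,\beta,2n)$ and $2n/\gcd(r,\beta,2n)$ are both even, and odd otherwise.

The invariants $\mathsf{VW}(v)$ are regular at $t=1$. We use the following results from [O2, §4.2, and Theorem 1.3 with its proof].

* **(V1)** The refined Toda formula holds: $\mathcal L_\beta=\mathcal T_\beta(\mathsf{VW})$.
* **(V2)** $\mathsf{VW}(v)$ is independent of the polarization. It depends only on the square, divisibility and type of $v$.
* **(V3)** $\mathsf{VW}(v)=0$ if $(v/\operatorname{div}v)^2<-1$.
* **(V4)** $\mathcal L^0_\beta=\mathcal T_\beta(\mathsf{VW}^0)$. Moreover, $\mathcal L=\mathcal L^0$ implies $\mathsf{VW}=\mathsf{VW}^0$.

Clearly $\mathsf{VW}^0$ also satisfies (V2) and (V3). Put
$$\varphi=\mathsf{VW}-\mathsf{VW}^0,\qquad R=\mathcal L-\mathcal L^0.$$
Then $R_\beta=\mathcal T_\beta(\varphi)$, so $R_\beta$ depends only on $\beta^2$ and $\operatorname{div}\beta$.

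**Lemma 5.1.** *If $v$ is primitive, then $\varphi(v)=0$.*

*Proof.* By (V3) we may assume $v^2\ge-1$. If $v^2=2k-1$ is odd, (V2) reduces us to $v=(1,0,-k)$. The moduli space is then two copies of $\operatorname{Hilb}^kY$, and $\mathsf{VW}(v)=2b(k-\frac12;t)$ [O2, §4.1].

Suppose $v^2$ is even. We must show that $\mathsf{VW}(v)=0$. If $v$ has odd type, then $r$ and $\beta$ are divisible by $2$ and $n$ is odd, so $8\mid v^2$. By (V2), we may therefore replace $v$ by $(0,\beta',1)$, with $\beta'\in\Lambda_+$ primitive or twice a primitive class according to the type. For this class, semistability equals stability.

Let $(E,\phi:E\to E\otimes K_Y)$ be a $\mathbb T$-fixed stable Higgs pair. As $K$ is numerically trivial, $\phi$ preserves the Harder–Narasimhan filtration of $E$. So $E$ is semistable, and hence stable. Since $\phi$ is nilpotent, it vanishes.

The fixed locus is thus the moduli space $M$ of stable sheaves on $Y$. On it, $T=T_M-tT_M^\vee$ with $T_M=\mathcal O-\chi(\mathcal E,\mathcal E)$. So $\mathsf{VW}(v)$ is the integral over $[M]^{\rm vir}$ of a polynomial in the classes $\operatorname{ch}_k(T_M)$. By (2.2), these vanish for odd $k$. The virtual dimension $v^2+1$ is odd, so the integral is zero. ∎

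### 5.2 A lemma on elliptic functions

Recall that $w=q^2$. Define $\Phi_0,\Phi_1\in\mathbb C(p)[[q]]$ to be the even and odd parts in $q$ of
$$\Phi=\frac{p^2}{(1-p^2)^2}+\sum_{r\ge1}q^{r^2}\Big(r+\sum_{n\ge1}(n+r)(p^{2n}+p^{-2n})q^{2rn}\Big).$$
They collect the terms with $r$ even (including the first term) and with $r$ odd, respectively.

**Lemma 5.2.** *Let $h_0,h_1\in\mathbb C((q))$ and $\Psi=h_0\Phi_0+h_1\Phi_1$. Suppose that all Laurent coefficients of $\Psi(e^z)$ at $z=0$ lie in $\Bbbk$. Then $h_0=h_1=0$.*

*Proof.* We use the classical expansion (see [O1, (2.3)])
$$\Theta(p,q)^{-2}=\frac p{(1-p)^2}+\sum_{r\ge1}q^{r^2}\Big(2r+\sum_{n\ge1}(2r+n)(p^n+p^{-n})q^{rn}\Big).$$
Its even part in $p$ is $2\Phi$. So $\Phi_0$ and $\Phi_1$ are linear combinations of the four functions $\Theta(\pm p,\pm q)^{-2}$.

Consider the four functions
$$\frac{\Theta(p^2,w)^2}{\Theta(p,w)^4\,\Theta(\pm p,\pm q)^2}.$$
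The rule $\Theta(pq^k,q)^2=q^{-k^2}p^{-2k}\Theta(p,q)^2$ shows that they are invariant under $p\mapsto pw$. They are also invariant under $p\mapsto p^{-1}$. The numerator cancels the zeros of $\Theta(\pm p,\pm q)^2$. So they are even elliptic functions on $\mathbb C^*/w^{\mathbb Z}$, whose only pole is at $p=1$ and has order at most $4$.

Let $\wp=z^{-2}+O(z^2)$ be the Weierstrass function of this curve. It follows that
$$\Theta(p^2,w)^2\,\Psi=\Theta(p,w)^4\,\big(P_2\wp^2+P_1\wp+P_0\big),\qquad P_i\in\mathbb C((q)).\tag{5.1}$$
This is an identity in $\mathbb C(p)((q))$. The Laurent coefficients in $z$ of $\wp$, $\Theta(e^z,w)$ and $\Psi$ lie in $\Bbbk$. Comparing the coefficients of $z^0,z^2,z^4$ shows successively that $P_2,P_1,P_0\in\Bbbk$.

Write $(\wp')^2=4\wp^3-g_2\wp-g_3$, where $g_2$ and $g_3$ are nonzero multiples of $G_4(w)$ and $G_6(w)$. Let $e_1$ be the value of $\wp$ at $p=-1$. It is a root of $4X^3-g_2X-g_3$. This cubic is irreducible over $\Bbbk=\mathbb C(G_2,g_2,g_3)$ by Gauss's lemma, because it is linear in $g_3$ with unit coefficient. So $1,e_1,e_1^2$ are linearly independent over $\Bbbk$.

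Differentiate the duplication formula $\wp'=-\Theta(e^{2z},w)/\Theta(e^z,w)^4$ at $z=\pi i$. This gives
$$\Theta(-1,w)^{-4}=\tfrac12\wp''(\pi i)=3e_1^2-g_2/4.$$
The left side of (5.1) is invariant under $p\mapsto-p$. Equating the values of the right side at $p=1$ and $p=-1$ gives
$$P_2\,(3e_1^2-g_2/4)=P_2e_1^2+P_1e_1+P_0.$$
By linear independence, $P_2=P_1=P_0=0$. So $\Psi=0$.

Finally, $\Phi_0$ has a pole at $p=1$, while $\Phi_1$ is nonzero and has none. Hence $h_0=h_1=0$. ∎

### 5.3 Induction on divisibility

**Theorem 5.3.** $\mathcal L=\mathcal L^0$.

*Proof.* We show that $R_\beta=0$ by induction on $\ell=\operatorname{div}\beta$. If $\ell=1$, every $(r,\beta,n)$ is primitive, and Lemma 5.1 applies.

Let $\ell\ge2$. Since $R_\beta$ depends only on square and divisibility, it suffices to prove the vanishing of
$$H(q)=\sum_{d\ge0}R_{\ell(s+df)}\,q^{\ell d}.$$
If $\beta\cdot f=\ell$, then $\operatorname{div}\beta$ divides $\ell$. By induction, only the classes $\beta=\ell(s+df+\alpha)$ with $\alpha\in E_8(-1)$ contribute to $R^{(\ell)}$. Such a class has the same square and divisibility as $\ell\big(s+(d+\alpha^2/2)f\big)$. Therefore
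$$R^{(\ell)}(q,x)=H(q)\,\vartheta(q^\ell,\ell x).\tag{5.2}$$
By Proposition 4.1 and Lemma 4.2, every coefficient of (5.2) in $\varepsilon,z,x$ lies in $\mathcal M$. Each is a power series in $q^\ell$.

*The case $\ell\ge3$.* By Lemma 4.3, (5.2) is independent of $q$. The part of $\vartheta(q^\ell,\ell x)$ that is quadratic in $x$ is nonzero and has no $q^0$ term. Its product with the power series $H$ can be independent of $q$ only if $H=0$.

*The case $\ell=2$.* We have $\vartheta(w,0)=240\,G_4(w)\in\Bbbk$. By Lemma 4.3, all coefficients of $H$ in $\varepsilon$ and $z$ lie in $\Bbbk$.

Let $\beta=2(s+df)$. The vector $(r,\beta,n)$ is primitive unless $r$ and $n$ are both even. By Lemma 5.1, only the vectors $2v'$ with $v'=(r',s+df,n')$ contribute to $\mathcal T_\beta(\varphi)$. Such a vector has divisibility $2$. Its type is the parity of $r'$, which is the parity of $v'^2$. By (V2) we may write
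$$\varphi(2v')=c(v'^2/2)=c\big(d-r'n'-r'^2/2\big),\qquad c(j)\in\mathbb Q[[\varepsilon]],\quad j\in\tfrac12\mathbb Z.$$
By (V3), $c(j)=0$ for $j<-\frac12$.

Suppose some $c(j)$ is nonzero. Let $\varepsilon^k$ be the lowest power occurring in any $c(j)$, and let $c_k(j)$ be its coefficient. Put
$$h_0=\sum_{j\in\mathbb Z}c_k(j)\,q^{2j},\qquad h_1=\sum_{j\in\frac12+\mathbb Z}c_k(j)\,q^{2j}.$$
We have $[2n'+2r']_t=2(n'+r')+O(\varepsilon)$. By the definition of $\mathcal T_\beta$, the $\varepsilon^k$ coefficient of $H$ is therefore
$$-2\,(h_0\Phi_0+h_1\Phi_1).$$
Lemma 5.2 gives $h_0=h_1=0$, contradicting the choice of $k$. So all $c(j)$ vanish, and $H=0$. ∎

Corollary B follows from Theorem 5.3 and (V4).

**Proof of Theorem A.** Since $(Q^K)^2=1$, it suffices to check the formula after setting $Q^K=1$ and after setting $Q^K=-1$. Put $y=p^at^bQ^\gamma$.

For $Q^K=1$, the fraction in Theorem A becomes
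$$\frac{1+y}{1-y}=\exp\Big(2\sum_{k\text{ odd}}\frac{y^k}k\Big).$$
So the product is $\exp\mathcal L^0$, which equals $\bar Z$ by Theorem 5.3.

For $Q^K=-1$, the fraction becomes $(1+y^2)/(1-y^2)$. The substitution $Q^\gamma\mapsto Q^{2\gamma}$ factors through $\Lambda$, so by the previous case the product is $Z(p^2,t^2,Q^2)$. By Theorem 2.2, this equals $Z(p,t,Q)$ when $Q^K=-1$. ∎
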